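\documentclass[a4paper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\wh}{\widehat}
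\newcommand{\tpi}{2\pi\sqrt{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\spl}{\mathrm{sp}}

\title{Periods of tropical varieties and\\ localization of limit Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a localization formula for the limit mixed Hodge structure of a degenerating family of varieties. It recovers the middle cohomology, with its integral structure and monodromy, from the vertices and edges of a tropicalization, and it applies to every projective degeneration after a change of embedding. For every family with smooth tropicalization, of any dimension and codimension, we obtain the limiting polarized logarithmic Hodge structure in terms of tropical cohomology and hypergeometric integrals of hyperplane arrangements. If the local matroids are series--parallel, the rational structure is given by a Gamma class which is read off from the edges. We also show that no Gamma class exists in general.
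\end{abstract}

\section{Introduction}

A family of projective manifolds over a punctured disk, with unipotent monodromy, leaves a limit mixed Hodge structure at the origin. In the language of Kato--Usui \cite{KU09}, this is a polarized logarithmic Hodge structure (PLH) on the standard log point. Yamamoto \cite{Yam22} proposed that the PLH should be computable from a tropicalization of the family. He did this for toric Calabi--Yau hypersurfaces by means of Iritani's mirror theorem \cite{Iri11}. For a general family with smooth tropicalization, the weight graded pieces of the limit are tropical cohomology groups \cite{IKMZ19}. The extensions between these pieces, which is where numbers such as $\zeta(3)$ occur, have been computed only for special classes, mainly hypersurfaces.

In this paper we determine these extensions in the middle degree for all such families. The idea is to twist the cohomology by $x^s$, where $x$ is the coordinate of the ambient torus and $s$ is a formal variable. The twisted cohomology behaves like the equivariant cohomology of a space with a torus action, with the tropicalization as moment graph. No mirror manifold is needed.

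Our setting is as follows. Let $M$ be a lattice of rank $r$, let $N$ be its dual, and put $T:=N\otimes\C^\times$. Let $K$ be the field of convergent Laurent series in $t$. Let $X\subset T_K$ be a smooth, closed, geometrically connected subvariety of dimension $d\ge1$, with fibers $X_q\subset T$ for small $q\neq0$ and tropicalization $B\subset N_\R$. For $w\in B$, the initial degeneration $\ini_wX\subset T$ is the limit of $t^{-w}X$. We assume that $X$ is \emph{sch\"on}, that is, all $\ini_wX$ are smooth. After a finite base change, which we always make, $B$ has a unimodular polyhedral decomposition $\cP$ (Section \ref{sc:model}). The initial degeneration is constant on the interior of each cell $\sigma$, and we denote it by $U_\sigma$.

The \emph{residual part} $H^d_\res(X_q)$ is the image of $H^d_c(X_q,\Q)\to H^d(X_q,\Q)$, with the lattice induced from $H^d(X_q,\Z)$. It is polarized by the intersection form, and for toric hypersurfaces it is the residual part of \cite{Iri11,Yam22}. If $X_q$ is the complement of a normal crossing union of smooth hyperplane sections in a projective manifold, it is the primitive middle cohomology of that manifold.

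Let $S:=\operatorname{Sym}N_\Q$, regarded as the graded ring of polynomials in $s\in M_\C$. We write $\wh S:=\C[[s]]$ for its complex completion, and $\fm$ for the ideal of the origin in either ring. The group ring $R:=\Z[N]$ embeds in $\wh S$ by $z^n:=\exp(\tpi\la s,n\ra)$. Let $I\subset R$ be the augmentation ideal. For a module $E$ over $R$ or $S$, we write $\wh E$ for its extension of scalars to $\wh S$. The branches of $x^s:=\exp\la s,\log x\ra$ span a local system $\cL$ of free $R$-modules of rank one on $T$. The \emph{Alexander module} of a smooth closed subvariety $U\subset T$ of dimension $d$ is
\[
A(U):=H^d(U,\cL).
\]
We put $\cL_k:=\cL\otimes_R(R/I^k)_\Q$. Then $\wh A(U)$ is the inverse limit of the complexified mixed Hodge structures $H^d(U,\cL_k)$. For cells $\sigma\subset\tau$ there is a restriction map $A(U_\sigma)\to A(U_\tau)$, which depends only on $U_\sigma$ and on the direction of $\tau$. These notions are recalled in Section \ref{sc:alex}. Our first main theorem is the localization formula.

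\begin{theorem}\label{th:1}
Let $X$ be sch\"on.
\begin{enumerate}
\item There is an exact sequence of $R$-modules
\[
0\to A(X_q)\to\bigoplus_{\dim\sigma=0}A(U_\sigma)\to\bigoplus_{\dim\sigma=1}A(U_\sigma)\to\bigoplus_{\dim\sigma=2}A(U_\sigma)\to\cdots,
\]
where $\sigma$ runs over the bounded cells. Thus $A(X_q)$ is the module $A(B)$ of tuples $(b_v)\in\bigoplus_vA(U_v)$, indexed by the vertices, that agree along every bounded edge.
\item One has $H^d(X_q,\Z)=A(B)/IA(B)$. The monodromy is induced by $(b_v)\mapsto(z^vb_v)$.
\item The limit mixed Hodge structure on $H^d(X_q)$ is obtained by restricting the Hodge and weight filtrations of $\bigoplus_v\wh A(U_v)$ to $\wh A(B)$, and then passing to $\wh A(B)/\fm\wh A(B)$.
\end{enumerate}
\end{theorem}

The sch\"on condition restricts the embedding and not the family:

\begin{corollary}\label{cr:all}
Consider any projective semistable degeneration of connected $d$-folds. There are dense open subsets $U_1,\dots,U_n$ of the components of the special fiber, and closed embeddings $U_i\subset T$, such that the limit mixed Hodge structure on the primitive middle cohomology is a subquotient of $\bigoplus_iH^d(U_i,\cL_k)$ for large $k$.
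\end{corollary}

We turn to smooth tropicalizations. An \emph{arrangement complement} in $T$ is a subvariety which, in suitable monomial coordinates, is the intersection of $(\C^\times)^r$ with an affine linear subspace. We call $X$ \emph{tropically smooth} if every $\ini_wX$ is an arrangement complement. This holds exactly when $B$ is a tropical manifold \cite{KP11,KS12}, and it covers the projective families of \cite{IKMZ19}. Let $\cF^p$ be the sheaf of tropical $p$-forms on $B$. Its stalk $\cF^p(\sigma)$ is the quotient of $\bigwedge^pM_\Q$ by the forms that vanish on all cells containing $\sigma$. With the identity tensor $\eta\in M\otimes N$, we set
\[
\cA:=\operatorname{Coker}\bigl(\eta\wedge\colon\cF^{d-1}\otimes S\to\cF^d\otimes S\bigr),\qquad\cA(B):=H^0(B,\cA).
\]
The graded $S$-module $\cA(B)\subset\bigoplus_v\cA(v)$ depends only on $B$. Multiplying the $v$-th component by $-\la s,v\ra$ defines an endomorphism $c_B$ of it, which plays the role of the radiance obstruction in \cite{Yam22}. At each vertex, the twisted de Rham theorem gives an isomorphism $P_v\colon\wh A(U_v)\to\wh\cA(v)$. Its inverse is given by the Taylor expansions in $s$ of the Aomoto--Gelfand hypergeometric integrals $\int_\gamma x^{-s}\alpha$, where $\alpha\in\cF^d(v)$ and $\gamma$ is a twisted cycle in $U_v$.

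\begin{theorem}\label{th:2}
Let $X$ be tropically smooth, and put $H^i:=H^i(B,\cF^{d-i})$.
\begin{enumerate}
\item There is a natural graded isomorphism $\cA(B)/\fm\cA(B)\cong\bigoplus_iH^i$.
\item The map $(P_v)$ sends $A(B)$ into $\wh\cA(B)$. Let $H_\Z$ be its image in $\bigoplus_iH^i_\C$. The limit mixed Hodge structure on $H^d(X_q,\Z)/\mathrm{torsion}$ is $H_\Z$ with
\[
F^p=\bigoplus_{i\le d-p}H^i_\C,\qquad W_{2p}=W_{2p+1}=\bigoplus_{i\ge d-p}H^i_\C,
\]
and the monodromy is $\exp(-\tpi\,c_B)$.
\item The PLH of the residual part is the restriction of these data to the sum of the images of the maps $H^i_c(B,\cF^{d-i})\to H^i$. Its polarization is $Q(\alpha,\beta)=\pm(\tpi)^d\int_B\tilde\alpha\cup\beta$, where $\tilde\alpha$ is a compactly supported lift of $\alpha$ and the sign is the one that makes $Q$ positive.
\end{enumerate}
\end{theorem}

For a large class of tropical manifolds the maps $P_v$ can be evaluated. Call a vertex $v$ \emph{essential} if the fan of $B$ at $v$ is not invariant under translation along any line. Equivalently, the matroid $\sM_v$ of $U_v$ is connected, or its beta invariant $\beta(\sM_v)=|\chi(U_v)|$ is non-zero. Theorem \ref{th:1} gives $\sum_v\beta(\sM_v)=|\chi(X_q)|$. We say that $B$ is \emph{series--parallel} if the number of essential vertices is as large as possible, that is, it equals $|\chi(X_q)|$, and this number is not zero. Then $\beta(\sM_v)=1$ at each essential vertex, which characterizes series--parallel matroids \cite{Bry71}.

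Such a matroid is regular and has only one realization up to rescaling \cite{Oxl11}. Hence $U_v=a_v\cdot U_v^0$, where $U^0_v$ is defined by a totally unimodular matrix. The points $a_v\in T$ are the leading coefficients of the family. Let $E_v\subset N$ be the finite set of primitive vectors $e$ such that $v+\epsilon e\in B$ for small $\epsilon>0$ and the fan of $B$ at that point is invariant along exactly one line. These are the directions of the true edges of $B$ at $v$. We set
\begin{equation}\label{eq:gamma}
\wh\Gamma_v:=\prod_{e\in E_v}\Gamma(1+\la s,e\ra),\qquad p_k:=\Bigl(\sum_{e\in E_v}\la s,e\ra^k\Bigr)_v .
\end{equation}
We will see that $\cA(B)$ embeds in the sum of the $\cA(v)$ over the essential vertices. A tuple of homogeneous polynomials of degree $k$, indexed by these vertices, is a \emph{multiplier} if it preserves $\cA(B)$. Multipliers act by commuting operators $H^i\to H^{i+k}$.

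\begin{theorem}\label{th:3}
Let $X$ be tropically smooth with $B$ series--parallel. Then $p_k$ is a multiplier for every odd $k\ge3$. There is a complex multiplier $\ell$ of degree one with $\ell_v\equiv\log a_v$ modulo $\tpi\,N_\Q$, and
\[
H_\Z\otimes\Q=\exp\Bigl(\ell-\sum_{k\ge3\text{ odd}}\frac{\zeta(k)}{k}\,p_k\Bigr)\cdot\bigoplus_i(\tpi)^{i-d}H^i(B,\cF^{d-i}).
\]
If all $a_v$ have finite order, one can take $\ell=0$. In all cases the Mumford--Tate group of the limit has abelian unipotent radical.
\end{theorem}

The sum over $k$ is the odd part of $\log\wh\Gamma_v$; the even part does not affect the rational structure. So the limit is read off from $B$ and the leading coefficients. Products of pairs of pants have $\beta=1$. Hence the theorem covers hypersurfaces and complete intersections with unimodular subdivisions, as soon as $\chi(X_q)\neq0$. It also allows vertices that are not such products, for example that of the graph $K_{2,3}$.

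The last theorem shows that the local terms of Theorem \ref{th:2} cannot be simplified in general.

\begin{theorem}\label{th:4}
Let $U$ be an arrangement complement of dimension $n\geq 1$ with connected matroid, and let $j\ge1$. There is a tropically smooth family such that $H^n(U,\cL_j)$ is, up to Tate twist, a subquotient of the limit of its residual part.

Consequently there are tropically smooth families for which the Mumford--Tate group of this limit has non-abelian unipotent radical. For them no formula as in Theorem \ref{th:3} holds, whatever commuting rational operators of positive degree are used.
\end{theorem}

We now describe earlier work. Limit Hodge numbers were obtained from tropical geometry in \cite{KS12,IKMZ19}, and the monodromy on the graded pieces in \cite{MZ14,AP20}. Gamma classes in limit periods were found for toric Calabi--Yau families by Iritani \cite{Iri11}, and by a tropical method in \cite{AGIS20}. For unimodular hypersurfaces, Yamamoto computed the periods of spheres and tori, and the PLH of plane curves, in \cite{Yam24}. He treated the lifts of a further class of tropical cycles in \cite{Yam26}. Asakura and Matsubara-Heo \cite{AM26} used GKZ systems to identify an algebra of special values containing the limit periods of generic degenerations of projective hypersurfaces. Ruddat and Siebert \cite{RS20} computed the periods of toric degenerations over tropical $1$-cycles.

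The key input here is the exactness of the Mellin transform, due to Gabber and Loeser \cite{GL96}; see \cite{EHMW21} for other uses of it in Hodge theory. The shape of Theorem \ref{th:1} is modelled on the description of equivariant cohomology in \cite{CS74,GKM98}. Splitting a twisted integral into regions is familiar in physics \cite{BS98}, and the corresponding additivity of Euler characteristics appears in \cite{Spe08,ABF23}. The local input for Theorem \ref{th:3} is Varchenko's determinant formula \cite{Var89,DT97}.

The paper is arranged as follows. Section \ref{sc:alex} collects the facts on Alexander modules that we need. In Section \ref{sc:model} we construct a map from a model of $X_q$ to $B$. Theorem \ref{th:1} and Corollary \ref{cr:all} are proved in Section \ref{sc:proof1}, and Theorem \ref{th:2} in Section \ref{sc:periods}. Section \ref{sc:gamma} treats the Gamma class, and Section \ref{sc:univ} contains the proof of Theorem \ref{th:4}.

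\section{Alexander modules}\label{sc:alex}

In this section $U\subset T$ is a smooth closed subvariety of pure dimension $d$. As a local system of $R$-modules, $\cL$ is pulled back from the compact torus by the argument map. In particular it is invariant under translation by positive real points of $T$.

\begin{lemma}\label{lm:van}
\begin{enumerate}
\item $H^i(U,\cL)=0$ for $i\ne d$. The $R$-module $A(U)$ is finitely generated of rank $(-1)^d\chi(U)$, and $H^d(U,\cL\otimes_RE)=A(U)\otimes_RE$ for every $R$-module $E$.
\item If $U$ is invariant under the one-parameter subgroup $e\in N$, then $z^e-1$ kills $A(U)$. Hence $\la s,e\ra$ kills $\wh A(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $U$ is affine, $R\Gamma(U,\cL)$ is represented by finite free $R$-modules in degrees $0,\dots,d$. So in (1) only the vanishing for $i<d$ needs proof. For a perverse sheaf $\mathcal G$ on $T$ with coefficients in any field, one has $H^i(T,\mathcal G\otimes\cL)=0$ for $i\neq0$ (\cite[Theorem 3.4.1]{GL96}, \cite[Theorem 3.2]{LMW18}). Apply this to the constant sheaf on $U$ shifted by $d$, and let $i<d$. With coefficients $\Q$, we find that the finitely generated $R$-module $H^i(U,\cL)$ is killed by a positive integer. With coefficients $\mathbb F_p$, we find that it is $p$-divisible for every prime $p$. So it is zero.

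For (2), the action of the unit circle is an isotopy from the identity of $U$ to itself, and it acts on $\cL$ by $z^e$.
\end{proof}

The sheaf $\cL\otimes_R\wh S$ consists of the flat sections of $\nabla=d-\eta$ on $\cO_T[[s]]$, where $\eta$ is viewed as the form $d\log x^s$. Let $F^{-p}$ consist of the polynomials in $s$ of degree at most $p$, and put $W_{-2p}:=\fm^p$. This makes $\cL_k$ an admissible variation of mixed Hodge structure, the logarithm sheaf of \cite{BD94}. Hence $\wh A(U)/\fm^k\wh A(U)=H^d(U,\cL_k)\otimes\C$ carries a mixed Hodge structure \cite{Sai90}.

Deligne's bigradings are compatible as $k$ varies, so $\wh A(U)=\prod I^{p,q}$. An inverse limit of morphisms of mixed Hodge structures preserves these bigradings, and is therefore strict for $F$ and $W$. Multiplication by an element of $N$ has type $(-1,-1)$. The rational structure is
\[
\wh A(U)_\Q:=A(U)\otimes_R\wh S_\Q,\qquad\wh S_\Q:=\Q[[\tpi\,s]].
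\]
The ring $\wh S_\Q$ is flat over $R$, and $\wh S$ is faithfully flat over $\wh S_\Q$.

The next lemma uses the viewpoint of \cite{LS91}.

\begin{lemma}\label{lm:tf}
If $U$ is connected and $\chi(U)\neq0$, then $\wh A(U)$ is a torsion-free $\wh S$-module.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the top cohomology of the algebraic de Rham complex $(\Omega^\bullet(U)[s],\nabla)$. This is the module of global sections of the $D$-module direct image of $\cO_U$ on $T$, with the coordinates of $s$ acting as invariant vector fields. It is a simple module over the ring of differential operators, by Kashiwara's equivalence and because $T$ is affine. Monomials on $T$ normalize $\C[s]$, so the $\C[s]$-torsion of $\mathcal M$ is a submodule. Thus $\mathcal M$ is either torsion or torsion-free over $\C[s]$.

Let $O$ be the localization of $\C[s]$ at the origin, and let $(\overline U,D)$ be a normal crossing compactification of $U$. The residue of $\nabla$ along a component of $D$ is a linear form in $s$. Adding a non-zero integer to it gives a unit of $O$. By the usual filtration by pole order \cite{Del70}, the inclusion $\Omega^\bullet(\log D)\otimes O\to\Omega^\bullet(*D)\otimes O$ is therefore a quasi-isomorphism. Hence $\mathcal M\otimes O$ is finitely generated over $O$.

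By the comparison theorem of \cite{Del70}, its reduction modulo $\fm^k$ is $H^d(U,\cL_k)\otimes\C$. So its completion is $\wh A(U)$, which has positive rank. Thus $\mathcal M\otimes O$ is torsion-free. It embeds in a free module of finite rank, and so does its completion.
\end{proof}

Let $e\in N$, and suppose that the limit $U':=\ini_eU$ of $u^{-e}U$ as $u\to0$ is smooth. Then these varieties form a smooth family over $u\in\C$, and $U'$ is invariant under $e$. For small $u>0$ we can transport a compact deformation retract of $U'$ into $u^{-e}U$, and then translate it by $u^e$ into $U$. This defines the \emph{restriction map} $\rho\colon A(U)\to A(U')$.

Now let $U$ be an arrangement complement. Let $\cF^p(U)$ be the $\Q$-span of the $p$-forms $d\log x^{m_1}\wedge\dots\wedge d\log x^{m_p}$ on $U$. By Brieskorn's theorem, $H^p(U,\Q)=(\tpi)^{-p}\cF^p(U)$, and the same holds over $\Z$. For $U=U_\sigma$, this space is the tropical stalk $\cF^p(\sigma)$ \cite{IKMZ19}. Let $\cA(U)$ be the top cohomology of the complex $(\cF^\bullet(U)\otimes S,-\eta\wedge)$.

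\begin{lemma}\label{lm:arr}
\begin{enumerate}
\item The inclusion of $\cF^\bullet(U)\otimes\wh S$ in the twisted de Rham complex is a quasi-isomorphism. Hence $\wh A(U)\cong\wh\cA(U)$, and $\cF^\bullet(U)\otimes S$ is a resolution of $\cA(U)$.
\item The degree $k$ part of $\wh\cA(U)$ is $I^{d-k,d-k}$.
\item The restriction map $\wh\cA(U)\to\wh\cA(\ini_eU)$ is induced by the identity of $\bigwedge^dM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Filter both complexes by the powers of $\fm$. On the graded pieces the claim is Brieskorn's theorem. Exactness below degree $d$ then follows from Lemma \ref{lm:van}; it is also a theorem of \cite{EPY03}.

(2) The quotient $\fm^k\wh A(U)/\fm^{k+1}\wh A(U)$ is a quotient of $H^d(U)\otimes\operatorname{Sym}^kN$, so it is pure of type $(d-k,d-k)$. A logarithmic $d$-form times a polynomial of degree $k$ lies in $F^{d-k}$. The claim follows.

(3) Let $\alpha\in\bigwedge^dM$, and let $\rho_u\colon\wh A(u^{-e}U)\to\wh A(U')$ be the map given by transport of cycles. The integrals of $x^{-s}\alpha$ over transported cycles are continuous in $u$. So $\rho_u[\alpha]\to[\alpha]$ as $u\to0$, modulo each power of $\fm$. Translation by $u^e$ preserves $\alpha$ and multiplies $x^s$ by $u^{\la s,e\ra}$. This factor acts trivially on $\wh A(U')$ by Lemma \ref{lm:van}(2). Hence $\rho_u[\alpha]=\rho[\alpha]$ for all small $u$, and $\rho[\alpha]=[\alpha]$. The classes $[\alpha]$ generate $\wh\cA(U)$.
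\end{proof}

\section{Semistable models and the map to the tropicalization}\label{sc:model}

We use the sch\"on condition in the following equivalent form \cite{LQ11,HK12}. After a finite base change, there is a smooth quasi-projective toric variety $\cT\supset T\times\C^\times$ such that:
\begin{itemize}
\item the last coordinate $t$ extends to a regular function on $\cT$ with reduced zero divisor;
\item the closure $\cX$ of the family in $\cT$ is proper over a small disk, and is transversal to all torus orbits.
\end{itemize}
We discard the orbits that miss $\cX$. The slice at height one of the fan of $\cT$ is then the decomposition $\cP$ of $B$. Each cell is the sum of a lattice simplex and a simplicial cone. The special fiber $Y$ is reduced, and it forms a normal crossing divisor together with the horizontal boundary $D$. The stratum of $Y$ corresponding to $\sigma\in\cP$ is $Y_\sigma=U_\sigma/T_\sigma$, where $T_\sigma$ is the subtorus parallel to $\sigma$. It lies in $D$ if and only if $\sigma$ is unbounded.

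The following is a version of the construction in \cite{LQ11}.

\begin{proposition}\label{pr:emb}
Let $\cX$ be a projective semistable degeneration with special fiber $Y_1+\dots+Y_n$. After shrinking the disk, $\cX$ arises as above, for a divisor $D$ that cuts out smooth hyperplane sections of the general fiber.
\end{proposition}

\begin{proof}
Take a power $L_0$ of the polarization so high that $L_0$ and all $L_i:=L_0(-Y_i)$ are relatively very ample. For each $i$, choose general sections of $L_i$ that embed $\cX$ in $\bP^{m_i}$ over the disk. By Bertini's theorem, the zero divisors of all these sections form a normal crossing divisor with $Y$. Let $D$ be their union.

Let $H_i$ be the hyperplane classes on $\prod_i\bP^{m_i}$. Then $H_0-H_i$ pulls back to $\cO(Y_i)$, which has a canonical section $y_i$. The section $u:=y_1\cdots y_n/t$ of the pull-back of $\sum_i(H_0-H_i)$ vanishes nowhere. Let $\cT$ be the fiber product over $\prod_i\bP^{m_i}$ of the total spaces of the line bundles $H_0-H_i$ and of the $\C^\times$-bundle of $\sum_i(H_0-H_i)$. It is a smooth quasi-projective toric variety, on which $t=y_1\cdots y_n/u$ is a regular character with reduced zero divisor. The chosen sections embed $\cX$ in $\cT$. The toric divisors pull back to the $Y_i$ and the divisors making up $D$, so $\cX$ is transversal to the orbits.
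\end{proof}

The real oriented blow-up of $\cX$ along $Y+D$ is a locally trivial bundle over the real oriented blow-up $[0,\varepsilon)\times S^1$ of the disk \cite{NO10}. Let $Z$ be its fiber over $(0,1)$. This is a compact topological manifold whose boundary is the part over $D$, and whose interior is homeomorphic to $X_q$. The argument map, and hence $\cL$, extends to the blow-up.

The part of $Z$ over $Y_\sigma$ is $Z_\sigma=U_\sigma/T^{>0}_\sigma$, where $T^{>0}_\sigma$ is the positive real part of $T_\sigma$. In local normal crossing coordinates one sees that the closure $\overline Z_\sigma=\bigcup_{\tau\supset\sigma}Z_\tau$ is a compact manifold with corners, with interior $Z_\sigma$. Thus $\overline Z_\sigma$ is homotopy equivalent to $U_\sigma$.

Suppose that $e\in N$ points from $\sigma$ into the interior of $\tau$. Then $U_\tau=\ini_eU_\sigma$. If $x_u\in u^{-e}U_\sigma$ tends to $x\in U_\tau$, then the image of $u^ex_u$ in $Z_\sigma$ tends to the image of $x$ in $Z_\tau$. So the inclusion $\overline Z_\tau\subset\overline Z_\sigma$ induces the restriction map of Section \ref{sc:alex}. We set
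\[
\widetilde Z:=\bigcup_{\sigma\in\cP}\sigma\times\overline Z_\sigma\subset B\times Z,
\]
with projections $\pi\colon\widetilde Z\to B$ and $\varpi\colon\widetilde Z\to Z$. The map $\pi$ is proper, and its fiber over an interior point of $\sigma$ is $\overline Z_\sigma$.

\begin{lemma}\label{lm:top}
Pull-back by $\varpi$ identifies $H^\bullet(X_q,\cL)$, $H^\bullet(X_q,\Z)$ and $H_c^\bullet(X_q,\Z)$ with the corresponding groups of $\widetilde Z$. It respects cup products and the map from $H_c^\bullet$ to $H^\bullet$.
\end{lemma}

\begin{proof}
The fiber of $\varpi$ over a point of $Z_\tau$ is $\tau$. Contracting the cone factor of each cell retracts $\widetilde Z$ onto its part over the bounded cells. That part is proper over $Z$ with simplices as fibers. This proves the claim for ordinary cohomology, with coefficients in any local system on $Z$.

Over the interior of $Z$, the map $\varpi$ is proper with simplices as fibers. Over the boundary, each fiber is the product of a simplex and at least one closed half-line, and has no compactly supported cohomology. This proves the claim for compact supports. All the identifications are made by pull-back and extension by zero, so they have the stated compatibilities.
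\end{proof}

\section{Proof of Theorem \ref{th:1}}\label{sc:proof1}

\begin{proof}[Proof of Theorem \ref{th:1}]
(1) By proper base change, the sheaf $R^j\pi_*\cL$ is constant on the interior of each cell $\sigma$, with stalk $H^j(U_\sigma,\cL)$. By Lemma \ref{lm:van} it vanishes for $j\ne d$. Lemma \ref{lm:top} and the Leray spectral sequence give
\begin{equation}\label{eq:leray}
H^i(B,R^d\pi_*\cL)=H^{d+i}(X_q,\cL).
\end{equation}
The right hand side is $A(X_q)$ for $i=0$. It is zero for $i>0$, because $X_q$ is affine.

The open stars of the vertices cover $B$. Their non-empty intersections are the open stars of the bounded cells. On the open star of $\sigma$, the sheaf $R^d\pi_*\cL$ has sections $A(U_\sigma)$ and no higher cohomology. So the left hand side of \eqref{eq:leray} is computed by the \v Cech complex with terms $\bigoplus_\sigma A(U_\sigma)$. This proves (1). The first map of the sequence is restriction to the open subsets $Z_v=U_v$ of $Z$.

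(2) The first claim is Lemma \ref{lm:van}(1) for $E=R/I$. Near $Y_v$ we have $x=t^vx'$, where $x'$ restricts to the coordinate of $U_v$. Hence
\begin{equation}\label{eq:factor}
x^s=t^{\la s,v\ra}\,x'^{\,s}.
\end{equation}
When $\arg t$ increases by $2\pi$, the restriction of a flat class to $U_v$ is therefore multiplied by $z^v$. Since $A(X_q)$ injects into $\bigoplus_vA(U_v)$, this determines the monodromy.

(3) We use the theory of mixed Hodge modules \cite{Sai90}. Let $j$ be the inclusion of $\cX\setminus(Y\cup D)$ in $\cX$. Nearby cycles commute with projective direct images. So the limit mixed Hodge structure of $H^d(X_q,\cL_k)$ is $H^d(Y,\psi_tRj_*\cL_k)$, with underlying space $H^d(Z,\cL_k)$. Restriction to the open subset $Y_v\subset Y$ is a morphism of mixed Hodge structures to $H^d(Y_v,\psi_t\cL_k)$.

Near $Y_v$ the map $t$ is smooth. By \eqref{eq:factor}, the variation $\cL_k$ there is the logarithm sheaf in the variable $x'$, twisted by the nilpotent orbit $t^{\la s,v\ra}$. Passing to the limit removes exactly this factor. Hence $\psi_t\cL_k|_{Y_v}$ is the variation $\cL_k$ on $U_v$. Taking the inverse limit over $k$, we see that
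\[
\wh A(X_q)\to\bigoplus_v\wh A(U_v)
\]
is compatible with the mixed Hodge structures, where the source carries the limit structure. It is injective by (1) and flatness. By strictness, the filtrations of the source are induced from those of the target. Finally, the surjection $\wh A(X_q)\to H^d(X_q,\C)$ is induced by $\cL_k\to\Q$, so it is a morphism of limit structures and is also strict.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:all}]
Apply Proposition \ref{pr:emb}. The vertex varieties $U_v=Y_v$ are dense open subsets of the components of $Y$.

Let $V_q$ be the compact fiber. The kernel of $H^d(V_q)\to H^d(X_q)$ is the sum of the Gysin images of the boundary divisors. By the Lefschetz hyperplane theorem, this is the image of the Lefschetz operator. So the primitive cohomology embeds in $H^d(X_q)$. By duality it is also the image of $H^d_c(X_q)$, so it equals the residual part.

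By the Artin--Rees lemma, $\wh A(B)\cap\fm^k\bigoplus_v\wh A(U_v)$ is contained in $\fm\wh A(B)$ for large $k$. The claim now follows from Theorem \ref{th:1}(3).
\end{proof}

\section{Tropical periods and logarithmic Hodge theory}\label{sc:periods}

Once the coordinate $t$ is fixed, a PLH on the standard log point is determined by its lattice, polarization, monodromy and limit Hodge filtration \cite[Section 2.5]{KU09}. We compute these for tropically smooth $X$.

\begin{proof}[Proof of Theorem \ref{th:2}]
By Lemma \ref{lm:arr}, the local period maps form an isomorphism of sheaves $R^d\pi_*\cL\otimes_R\wh S\cong\wh\cA$, and $\cF^\bullet\otimes S$ is a resolution of $\cA[-d]$. Theorem \ref{th:1}(1) then gives $\wh A(B)\cong\wh\cA(B)$. It also gives $H^i(B,\cA)=0$ for $i>0$, since a finitely generated graded module vanishes if its completion does. Hence
\[
R\Gamma(B,\cF^\bullet\otimes S)\cong\cA(B)[-d].
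\]
Take the derived tensor product with $S/\fm$. The differential $\eta\wedge$ becomes zero, and in degree $d$ we obtain
\[
\bigoplus_iH^i(B,\cF^{d-i})\cong\cA(B)/\fm\cA(B).
\]
Give $\cF^p\otimes S_k$ the weight $p-k$. The differential preserves this weight, so the degree $i$ part of the right hand side corresponds to $H^i$. This proves (1).

By Lemma \ref{lm:arr}(2), the degree $i$ part of $\bigoplus_v\wh\cA(v)$ has type $(d-i,d-i)$. So (2) follows from Theorem \ref{th:1}(2) and (3).

For (3) we first compare this grading with the Leray filtration of $\pi$. We have isomorphisms
\[
R\pi_*(\cL\otimes_R\wh S)\cong\wh\cA[-d]\cong\cF^\bullet\otimes\wh S
\]
in the derived category. Their derived tensor product with $\wh S/\fm$ is an isomorphism
\begin{equation}\label{eq:split}
R\pi_*\C\cong\bigoplus_p\cF^p_\C[-p].
\end{equation}
On each stalk, the composite isomorphism before reduction is the de Rham isomorphism of Lemma \ref{lm:arr}(1). Indeed, both complexes have cohomology only in degree $d$, and there the two maps agree. So \eqref{eq:split} induces Brieskorn's isomorphisms $R^p\pi_*\C\cong\cF^p_\C$.

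It follows that the Leray spectral sequences of $\pi$ degenerate, with and without compact supports. Moreover the decomposition $H^d(X_q,\C)=\bigoplus_iH^i_\C$ of (2) splits the Leray filtration and induces the Leray isomorphisms on its graded pieces. In particular the Leray filtration on $H^d(X_q)$ is the limit weight filtration.

The pairing $H^d_c(X_q)\times H^d(X_q)\to H_c^{2d}(X_q)$ is compatible with the Leray filtrations. On the graded pieces it induces the tropical cup products
\[
H^i_c(B,\cF^{d-i})\times H^{d-i}(B,\cF^i)\to H^d_c(B,\cF^d),
\]
with the Koszul sign rule. Integration over $X_q$ and $(\tpi)^d\int_B$ both map $H^{2d}_c(X_q,\Z)=H^d_c(B,R^d\pi_*\Z)\cong\Z$ onto $\Z$, so they agree up to sign. The graded pairings are perfect by tropical Poincar\'e duality \cite{JSS19}. Hence the Leray filtration on $H^d_c(X_q)$ is dual to the one on $H^d(X_q)$, and it too is the limit weight filtration.

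The pairing and the map $H^d_c(X_q)\to H^d(X_q)$ are morphisms of limit mixed Hodge structures, and these structures are of Hodge--Tate type. They preserve Deligne's splittings, so under these splittings they coincide with their associated graded maps. These are the tropical pairing and the maps $H^i_c(B,\cF^{d-i})\to H^i$. This proves (3).
\end{proof}

\begin{remark}
The lattice that we use on the residual part is dual, under the polarization, to the image of $H_d(X_q,\Z)\cong H^d_c(X_q,\Z)$. So Theorem \ref{th:2} determines that lattice of cycles as well. We do not compute the integral cohomology of a compactification. Its rational primitive cohomology in degree $k<d$ embeds in that of a $k$-dimensional linear section, to which Corollary \ref{cr:all} applies.
\end{remark}

\section{The Gamma class}\label{sc:gamma}

In this section $B$ is series--parallel, and $v$ runs over the essential vertices. For a finitely generated graded $S$-module $E$ we put
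\[
E^\spl:=\prod_k(\tpi)^{k-d}E_k\subset\wh E .
\]
This is an $\wh S_\Q$-form of $\wh E$. We identify $\wh A(U_v)$ with $\wh\cA(v)$ by $P_v$. We will use the following consequence of faithful flatness: for $\wh S_\Q$-modules $E\subset E'$,
\begin{equation}\label{eq:ff}
E=E'\cap(E\otimes_{\wh S_\Q}\wh S).
\end{equation}

Choose coordinates in which $U_v$ is linear. The ground set of $\sM_v$ is $\{0,\dots,r\}$, where $0$ is the hyperplane at infinity. Let $e_1,\dots,e_r$ be the standard basis of $N$, and put $e_0:=-\sum_{i\ge1}e_i$ and $e_F:=\sum_{i\in F}e_i$.

The matroid of an initial degeneration of $U_v$ is the direct sum of the minors along a flag of flats. Its fan is invariant along a subspace whose dimension is the number of connected components minus one. Hence $E_v$ consists of the $e_F$ for the proper non-empty flats $F$ such that $\sM_v|F$ and $\sM_v/F$ are both connected. Connected minors of a series--parallel matroid have beta invariant one. So $\beta(\sM_v|F)\beta(\sM_v/F)$ is $1$ if $e_F\in E_v$, and is $0$ otherwise.

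\begin{lemma}\label{lm:bal}
One has $\sum_{e\in E_v}e=0$.
\end{lemma}

\begin{proof}
Let $m\in M$. Choose a unimodular fan structure on the tropicalization of $U_v$ such that $m$ does not change sign on any cone. Then $x^m$ extends to a morphism from the corresponding normal crossing compactification to $\bP^1$. We may assume that it is not constant, since otherwise $m$ vanishes on $E_v$.

The open boundary divisor of a ray $e$ is $\ini_eU_v/\C^\times$. Its Euler characteristic is $(-1)^{d-1}$ if $e\in E_v$, and is $0$ otherwise. Apply A'Campo's formula \cite{AC75} at $0$ and at $\infty$. It shows that $(-1)^{d-1}$ times the Euler characteristic of a general fiber of $x^m$ on $U_v$ equals both of the sums
\[
\sum_{e\in E_v,\ \la m,e\ra>0}\la m,e\ra\qquad\text{and}\qquad-\sum_{e\in E_v,\ \la m,e\ra<0}\la m,e\ra .\qedhere
\]
\end{proof}

\begin{proposition}\label{pr:local}
One has $\wh A(U_v)_\Q=a_v^s\,\wh\Gamma_v\cdot\cA(v)^\spl$.
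\end{proposition}

\begin{proof}
Translation by $a_v$ preserves logarithmic forms and multiplies $x^s$ by $a_v^s$. So we may assume that $U_v=U_v^0$. This is a real affine arrangement with $\beta(\sM_v)=1$ bounded chamber $\Delta$. In this case the determinant formula of Varchenko and Douai--Terao (\cite{Var89,DT97}; see \cite[Theorem 6.1]{MTV98}) evaluates a single integral. It gives an element $\phi\in\cF^d(v)\otimes S_d$ such that, when all $\la s,e_i\ra$ with $i\ge1$ have negative real part,
\begin{equation}\label{eq:var}
\int_\Delta|x|^{-s}\phi=\pm\prod_{e_F\in E_v,\ 0\notin F}\Gamma(1-\la s,e_F\ra)\prod_{e_F\in E_v,\ 0\in F}\Gamma(1+\la s,e_F\ra)^{-1}.
\end{equation}
The general formula has a further factor, a product of powers of the maxima of the $|x_i|$ on $\overline\Delta$. These maxima are attained at vertices of the arrangement, so they equal $1$ by total unimodularity.

The function $\Gamma(1+u)\Gamma(1-u)=\pi u/\sin\pi u$ is a unit of $\Q[[\tpi\,u]]$. Hence the right hand side of \eqref{eq:var} lies in $\wh\Gamma_v^{-1}\wh S_\Q^\times$. A branch of $x^{-s}$ on $\Delta$ differs from $|x|^{-s}$ by a unit of $\wh S_\Q$.

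After multiplication by a non-zero element of $R$, the chamber $\Delta$ is homologous to a compact twisted cycle, its regularization \cite{AK11}. Integration over it, divided by that element, defines an $\wh S$-linear map $\lambda\colon\wh A(U_v)\to\Frac\wh S$. It sends $A(U_v)$ into $\Frac R$, and it is the meromorphic continuation of $\alpha\mapsto\int_\Delta x^{-s}\alpha$. By Lemma \ref{lm:tf}, the module $\wh A(U_v)$ is torsion-free of rank one. Since $\lambda(\phi)\neq0$, the map $\lambda$ is injective.

Now $\phi\in\cA(v)^\spl$ and $\lambda(\wh\Gamma_v\phi)\in\wh S_\Q^\times$. So $\lambda$ maps both $\wh S_\Q$-forms $\wh A(U_v)_\Q$ and $\wh\Gamma_v\,\cA(v)^\spl$ into $\Frac\wh S_\Q$. By \eqref{eq:ff}, both are equal to $\lambda^{-1}(\Frac\wh S_\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3}]
By Lemma \ref{lm:tf}, the module $\wh\cA(B)\cong\wh A(X_q)$ is torsion-free. The modules at the non-essential vertices have rank zero. So $\wh\cA(B)$ embeds in the sum $\bigoplus_v\wh\cA(v)$ over the essential vertices. Put $g:=(a_v^s\wh\Gamma_v)_v$. By \eqref{eq:ff} and Proposition \ref{pr:local},
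\begin{equation}\label{eq:rat}
\wh A(B)_\Q=\wh\cA(B)\cap g\cdot\bigoplus_v\cA(v)^\spl .
\end{equation}
By Lemma \ref{lm:bal}, Euler's constant cancels in $\log g$. The homogeneous components of $\log g$ are therefore
\[
\gamma_1=(\la s,\log a_v\ra)_v,\qquad\gamma_k=(-1)^k\frac{\zeta(k)}{k}\,p_k\quad(k\ge2).
\]

Let $\cR_k\subset\bigoplus_vS_k$ be the $\Q$-space of multipliers of degree $k$. Let a field automorphism $\theta$ of $\C$ act coefficientwise on $\wh S$ and on each $\wh\cA(v)$, fixing $\wh S_\Q$ and $\cA(v)^\spl$. The module $\wh\cA(B)$ is stable under $\theta$, because it is spanned by $\cA(B)^\spl$. The module $g^{-1}\wh\cA(B)$ is also stable. Indeed, it is spanned by $g^{-1}\wh A(B)_\Q$, which is fixed by \eqref{eq:rat}.

Hence $g/\theta(g)$ preserves $\wh\cA(B)$. The same holds for its logarithm, and for each homogeneous component $\gamma_k-\theta(\gamma_k)$ of the logarithm. So the class of $\gamma_k$ modulo $\cR_k\otimes\C$ is fixed by every $\theta$. This means that
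\begin{equation}\label{eq:mod}
\gamma_k\in\cR_k\otimes\C+(\tpi)^k\bigoplus_vS_k .
\end{equation}

For odd $k\ge3$, the number $\zeta(k)/(\tpi)^k$ is not real, and in particular not rational. Since $p_k$ is rational, \eqref{eq:mod} forces $p_k\in\cR_k$. For $k=1$, \eqref{eq:mod} gives the multiplier $\ell$, which can be taken to be zero if all $a_v$ have finite order. For even $k$, the component $\gamma_k$ itself lies in $(\tpi)^k\bigoplus_vS_k$.

Thus $g=Gu$, where $G$ is the exponential in the statement of the theorem and the components of $u$ lie in $\wh S_\Q^\times$. Since $G$ is an automorphism of $\wh\cA(B)$, equation \eqref{eq:rat} becomes $\wh A(B)_\Q=G\cdot\cA(B)^\spl$. Reduction modulo $\fm$ gives the formula for $H_\Z\otimes\Q$.

Finally, use $G$ to identify $H_\Z\otimes\Q$ with $\bigoplus_i(\tpi)^{i-d}H^i$. Consider the semidirect product of the grading torus with the commutative unipotent group generated by the multipliers of positive degree. It is defined over $\Q$, and it contains the conjugate by $G^{-1}$ of the grading cocharacter. This conjugate is Deligne's grading of our Hodge--Tate structure. So the semidirect product contains the Mumford--Tate group, whose unipotent radical is therefore abelian.
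\end{proof}

\begin{example}
Let $X$ be the Calabi--Yau hypersurface $x_1+\dots+x_{d+1}+t/(x_1\cdots x_{d+1})=1$. The essential vertices are $v_0=0$ and the standard basis vectors $v_1,\dots,v_{d+1}$. The set $E_{v_j}$ consists of the vectors $v_i-v_j$ for $i\ne j$, together with minus their sum. Put $s_i:=\la s,v_i\ra$. Since $c_B$ is $-s_j$ at $v_j$, for odd $k$ we get
\[
p_k=\sum_i(c_B+s_i)^k-\Bigl((d+2)c_B+\sum_is_i\Bigr)^k .
\]
On $\cA(B)/\fm\cA(B)$ this acts as $\bigl((d+2)-(d+2)^k\bigr)c_B^k$. So the exponential in Theorem \ref{th:3} is that of the odd part of the logarithm of
\[
\Gamma(1+c_B)^{d+2}/\Gamma(1+(d+2)c_B).
\]
This is the Gamma class of a hypersurface of degree $d+2$ in $\bP^{d+1}$, in agreement with \cite{Iri11,Yam22}. For $d=3$ the exponential is $1+40\,\zeta(3)\,c_B^3$.
\end{example}

\section{Proof of Theorem \ref{th:4}}\label{sc:univ}

Let $U\subset(\C^\times)^r$ be linear in the coordinates $x_1,\dots,x_r$. We will realize a truncation of $\cL$ on $U$ by a family of products of Tate curves. Fix a large integer $k$. Put $J:=\{1,\dots,r\}\times\{1,\dots,k\}$, and write $i(a)$ for the first component of $a\in J$. Choose distinct positive integers $b_a$. With $f(y):=y_1+y_2+(y_1y_2)^{-1}$, define $X\subset U_K\times(\mathbb G_m^2)^J$ by
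\[
f(y^a)+t^{-1}=\xi_a,\qquad\xi_a:=t^{-1-b_a}x_{i(a)}\qquad(a\in J).
\]
It is a complete intersection in the product, and its projection $h$ to $U$ is flat with geometrically irreducible generic fiber.

\begin{lemma}
The family $X$ is tropically smooth.
\end{lemma}

\begin{proof}
Let $W\subset\mathbb G_m^3$ be the surface $f(y)+t^{-1}=\xi$. The monomials in an initial form of this equation have valuation at most $-1$. The product of the three monomials of $f$ is $1$, so at most two of them occur. The exponents that occur are therefore part of an affine basis of $\Z^3$, and $\ini W$ is an arrangement complement.

If $\val\xi>-1$, the initial form does not involve $\xi$. If $\val\xi<-1$, it has no constant term, and it is homogeneous for a one-parameter subgroup that has weight one on $\xi$. In both cases a monomial change of the $y$-coordinates gives $\ini W=\C^\times_\xi\times C$, where $C$ is an arrangement complement of dimension one.

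Take a point of the tropicalization of $X$ with $\val x=w$, and put $J_w:=\{a\mid w_{i(a)}=b_a\}$. This is the set of $a$ with $\val\xi_a=-1$. The variety $\ini_wU$ is invariant under scaling all the $x_i$ that have a given non-zero valuation by a common factor. The $b_a$ are distinct and non-zero. Hence $\ini_wU\cong U'\times(\C^\times)^{J_w}$, where $U'$ is linear and the $x_{i(a)}$ are the coordinates of the second factor.

So the initial forms of the equations of $X$ cut out
\[
U'\times\prod_{a\in J_w}\ini W\times\prod_{a\notin J_w}C_a
\]
in $\ini_wU\times(\C^\times)^{2|J|}$, up to a monomial change of coordinates. This has the expected dimension. The initial forms thus form a regular sequence, and they define the initial degeneration of $X$. A product of arrangement complements is an arrangement complement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:4}]
The family is algebraic in $t$, so we work with algebraic mixed Hodge modules. Let $\psi$ denote nearby cycles along $U\times\{0\}$. Near that locus, the fiber of $h$ is a product of elliptic curves $E_a$, each with three punctures. The $j$-invariant of $\{f=u\}$ is asymptotic to $\pm u^3$ as $u\to\infty$. So the Tate parameter of $E_a$ is $\pm\xi_a^{-3}(1+o(1))$. Hence $\psi H^1(E_a)$ is, over $\Q$ and up to Tate twist, the Kummer variation of the function $x_{i(a)}$. The tensor product of $k$ copies of a Kummer variation has its $k$-th symmetric power as a direct summand. It follows that $V:=\bigotimes_a\psi H^1(E_a)$ has, up to twist, the direct summand
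\[
\cL_\fa:=\cL\otimes_R\wh S_\Q/\fa,\qquad\fa:=\bigl((\tpi\,s_1)^{k+1},\dots,(\tpi\,s_r)^{k+1}\bigr),
\]
where $s_i:=\la s,e_i\ra$.

The cyclic permutation of the monomials of $f$ preserves the holomorphic form of $E_a$ and permutes its punctures transitively. So $H^1(E_a)$ is the invariant part of both $H^1_c$ and $H^1$ of the punctured curve. That curve has $H^0_c=0$ and $H^2=0$. By truncation and the K\"unneth formula we obtain morphisms
\[
V[-|J|]\to\psi Rh_!\Q\to\psi Rh_*\Q\to V[-|J|]
\]
whose composite is the identity. There are also natural morphisms
\[
R\Gamma_c(U,\psi Rh_!\Q)\to R\Gamma_c(X_q)_{\lim},\qquad R\Gamma(X_q)_{\lim}\to R\Gamma(U,\psi Rh_*\Q).
\]
Together they show that the map
\begin{equation}\label{eq:cU}
H^n_c(U,\cL_\fa)\to H^n(U,\cL_\fa)
\end{equation}
factors, up to twist, through the limit of $H^{n+|J|}_c(X_q)\to H^{n+|J|}(X_q)$. Thus the image of \eqref{eq:cU} is a subquotient of the limit of the residual part.

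Write $\wh A:=\wh A(U)$. The cokernel of $H^n_c(U,\cL)\otimes_R\wh S\to\wh A$ embeds in the twisted cohomology of the link at infinity of a normal crossing compactification of $U$. The local monodromies there are of the form $z^e$ with $e\neq0$. So this cokernel is killed by a product $\varphi\in S$ of non-zero linear forms, which does not depend on $k$. Hence the complexified image of \eqref{eq:cU} contains $\varphi\wh A/(\varphi\wh A\cap\fa\wh A)$.

By the Artin--Rees lemma, for large $k$ this surjects onto $\varphi\wh A/\varphi\fm^j\wh A$. By Lemma \ref{lm:tf}, multiplication by $\varphi$ identifies the latter with a Tate twist of $\wh A/\fm^j\wh A$. All these maps are morphisms of mixed Hodge structures. This proves the first claim.

For the second claim, take $U_\mu:=\bP^1\setminus\{0,1,\mu,\infty\}$, embedded by $(x,1-x,\mu-x)$. The spaces $H^1(U_\mu,\cL_j)$ form an admissible variation over $\mu\in\C\setminus\{0,1\}$. Its monodromy is trivial on the weight graded pieces, so its algebraic monodromy group is unipotent and connected.

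On $\wh A(U_\mu)\otimes\Frac\wh S$, the monodromy is that of the Gauss hypergeometric equation with indeterminate exponents. This is absolutely irreducible of rank two, and hence non-abelian. By Krull's intersection theorem, the monodromy of $H^1(U_\mu,\cL_j)$ is non-abelian for large $j$. For very general $\mu$, the connected algebraic monodromy group is contained in the Mumford--Tate group \cite{And92}. So the Mumford--Tate group of $H^1(U_\mu,\cL_j)$ has non-abelian unipotent radical.

The same then holds for every mixed Hodge structure that has a twist of it as a subquotient. On the other hand, the last paragraph of the proof of Theorem \ref{th:3} applies to any commuting rational operators of positive degree, and always yields an abelian unipotent radical.
\end{proof}

\end{document}
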